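# Unitary parabolic induction for p-adic classical groups is multiplicity free

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mœglin proved that if σ lies in an Arthur packet of a p-adic classical group, then the representation induced from σ and a Speh representation $u_\rho(a,b)$ is multiplicity free, of length at most $\min(a,b)+1$. We prove this for every irreducible unitary σ. More generally, parabolic induction of any irreducible unitary representation of any Levi subgroup is multiplicity free, with an explicit bound on the length. We also prove an irreducibility criterion of Knapp–Stein type for every irreducible σ, unitary or not. The proofs use no classification of representations of classical groups.

## 1. Introduction

Let $F$ be a non-archimedean local field of characteristic $\ne2$, and let $E$ be $F$ or a quadratic extension of $F$. A *classical group* is the full isometry group of a non-degenerate symplectic or quadratic space over $F$, or of a hermitian space over $E\neq F$. It need not be quasi-split. Since $O_{2n+1}=SO_{2n+1}\times\{\pm1\}$, our results also hold for odd special orthogonal groups.

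Write $GL_k=GL_k(E)$ and $\nu=|\det|_E$, and use $\times$ and $\rtimes$ for normalized parabolic induction. Put $\tau^\theta(g)=\tau({}^t\bar g^{-1})$, and call τ *self-dual* if $\tau^\theta\cong\tau$. For a unitary supercuspidal ρ, the Speh representation $u_\rho(a,b)$ is the unique irreducible subrepresentation of
$$\mathrm{St}(\rho,a)\nu^{(1-b)/2}\times\dots\times \mathrm{St}(\rho,a)\nu^{(b-1)/2}.$$

We call the representations
$$T=u_\rho(a,b)\qquad\text{and}\qquad T=u_\rho(a,b)\nu^{\alpha}\times u_\rho(a,b)\nu^{-\alpha}\quad(0<\alpha<\tfrac12)$$
*primes*, and put $m(T)=\min(a,b)$. Such a $T$ is self-dual exactly when ρ is. By Bernstein [Be], a product of irreducible unitary representations of general linear groups is irreducible, so the order of its factors does not matter. By Tadić [Ta], the irreducible unitary representations are exactly the products of primes, and the factors are unique.

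### Previous results

For induction from discrete series of symplectic and orthogonal groups, multiplicity one is due to Goldberg [Go].

Mœglin [Mœ] treated σ in an Arthur packet. She proved that $u_\rho(a,b)\rtimes\sigma$ is semisimple and multiplicity free, of length at most $\min(a,b)+1$, and that this bound is attained. She also proved that each summand stays irreducible when induced with further copies of $u_\rho(a,b)$.

More is known for split $Sp_{2n}$ and $SO_{2n+1}$ in characteristic zero, with σ still of Arthur type.

- Atobe [At] computed the decomposition explicitly. He also showed that $u_\rho(a,b)\nu^s\rtimes\sigma$ has multiplicity-free socle for real $s$.
- Bošnjak and Stadler [BS] gave an irreducibility criterion for several essentially Speh factors.
- Hazeltine, Jiang, Liu, Lo and Zhang [HJLLZ], and independently Atobe and Mínguez [AM], showed that reducibility of $u_\rho(a,b)\rtimes\sigma$ forces the intertwining operator to be non-scalar. See [HLL] for related work on even orthogonal groups.

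For the same two split families, the good-parity part of a unitary representation is of Arthur type [AM], and the unitary representations of purely bad parity are classified [Lo]. These theorems bring many unitary σ within reach of the results above, and they rely on the endoscopic classification. The full unitary dual is still unknown (see [Lo]).

### New results

For irreducible σ and self-dual irreducible τ, let $\kappa(\tau,\sigma)\in\operatorname{End}(\tau\rtimes\sigma)$ be the leading Laurent coefficient at $z=0$ of the standard intertwining operator $\tau\nu^z\rtimes\sigma\to\tau\nu^{-z}\rtimes\sigma$.

**Theorem A.** *Let σ and τ be irreducible unitary representations of a classical group and of $GL_k$. Let $T_1,\dots,T_n$ be the distinct self-dual prime factors of τ.*

1. *$\tau\rtimes\sigma$ is multiplicity free.*
2. *Its length equals that of $T_1\times\dots\times T_n\rtimes\sigma$ and is at most $\prod_i(m(T_i)+1)$.*
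3. *If π is an irreducible summand of $\tau\rtimes\sigma$ and $\tau'$ is any product of prime factors of τ, with repetitions allowed, then $\tau'\rtimes\pi$ is irreducible.*
4. *$\tau\rtimes\sigma$ is irreducible if and only if every $\kappa(T_i,\sigma)$ is a scalar.*

By Bernstein's theorem, this covers unitary induction from every Levi subgroup. When τ is a power of $u_\rho(a,b)$, it gives the assertions of Mœglin quoted above for all unitary σ.

Complementary series factors really do contribute to the length. Take the unitary representation $\sigma=\nu^{1-\alpha}\rtimes1$ of $SL_2$. Then $\nu^\alpha\times\nu^{-\alpha}\rtimes\sigma$ is reducible, because $\nu^{-\alpha}\times\nu^{1-\alpha}$ is.

**Theorem B.** *Let $T=u_\rho(a,b)$ be self-dual, and let σ be any irreducible representation of a classical group.*

1. *$T\rtimes\sigma$ is irreducible if and only if $\kappa(T,\sigma)$ is a scalar. In that case $T\times\dots\times T\rtimes\sigma$ is irreducible too.*
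2. *Suppose that $\min(a,b)=1$ or that $u_\rho(a-1,b-1)\rtimes\sigma$ is irreducible. Then $T\rtimes\sigma$ either has a unique irreducible subrepresentation or is a direct sum of two inequivalent irreducible representations.*

**Corollary C.** *Let $T=u_\rho(a,b)$ be self-dual and let σ be irreducible and unitary.*

1. *For every real $s$, the socle of $T\nu^s\rtimes\sigma$ is multiplicity free, of length at most $\min(a,b)+1$.*
2. *For all sufficiently small $s>0$, the representation $T\nu^s\rtimes\sigma$ is unitary if and only if $T\rtimes\sigma$ is irreducible.*

To my knowledge, Theorems A and B are new even for split $Sp_{2n}$ and $SO_{2n+1}$ in characteristic zero. For non-unitary σ, no bound on the socle is claimed beyond Theorem B(2).

### Method

Kang, Kashiwara, Kim and Oh [KKKO] study submodules of a product by adding a second copy of one factor and using the naturality of an R-matrix. Lapid and Mínguez [LM] adapted this to p-adic $GL_n$. For a self-dual factor and a classical group, the leading term of this argument gives very little. We use the *next* Laurent coefficient (Proposition 4). We then run through the chain $u_\rho(a,b),u_\rho(a-1,b-1),\dots$ and separate summands by eigenvalues, in the spirit of Okounkov and Vershik [OV]. Auxiliary Speh factors are also used, for a different purpose, in [AM] and [Lo].

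## 2. Preliminaries

A morphism and the morphisms obtained from it by parabolic induction are denoted by the same letter. The *degree* of a representation of $GL_k$ is $k$. Unitary representations of finite length are semisimple, and parabolic induction preserves unitarity.

### 2.1. Intertwining operators

Let $A,B$ be irreducible representations of general linear groups, and let $N\neq 0$ be a representation of finite length of a classical group. Put $A_z=A\nu^z$. We realize induced representations by functions on a good maximal compact subgroup, so that their spaces do not depend on $z$. Consider the standard intertwining operators
$$M_{A,B}(z):A_z\times B\to B\times A_z,\qquad K_{A,N}(z):A_z\rtimes N\to A^\theta_{-z}\rtimes N .$$
The Weyl element defining $K$ is chosen to act trivially on the space of the smaller classical group. If $A$ is self-dual, we fix an isomorphism $A^\theta\cong A$ once and for all.

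We use the following standard facts ([Wa, §IV], [Sa]).

- The operators are meromorphic in $z$ and generically bijective. Each has a non-zero leading Laurent coefficient at $0$, which intertwines the representations at $z=0$.
- $K_{A,N}$ is natural in $N$. In particular, for a subrepresentation $Y\subset N$, every Laurent coefficient maps $A\rtimes Y$ into $A^\theta\rtimes Y$.
- If $N$ is irreducible, then $A_z\rtimes N$ is irreducible for $z$ outside a discrete set.
- Up to a non-zero constant depending only on Haar measures,
$$K_{A,B\rtimes N}(z)=M_{B,A^\theta}(z)\circ\bigl(1_B\otimes K_{A,N}(z)\bigr)\circ M_{A,B}(z).\tag{1}$$

For orthogonal groups these facts follow by restriction to the identity component. For the third, restriction gives generic semisimplicity, and the geometric lemma shows that generically all endomorphisms are scalar.

**Lemma 1.** *Let $A,B$ be irreducible and unitary, with $A$ self-dual. Let σ be irreducible, and put $\kappa=\kappa(A,\sigma)$.*

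(a) *$\kappa^2$ is a scalar, which is non-zero if σ is unitary.*

(b) *κ preserves every subrepresentation of $A\rtimes\sigma$.*

(c) *There is a constant $c\ne0$, depending only on $A$, $B$ and the group, with the following property. Let $\lambda\ne0$ and let $\pi\subset B\rtimes\sigma$ be irreducible. Suppose either that $\kappa=\lambda$, or that $B=A$ and $\pi\subset\ker(\kappa-\lambda)$. Then $\kappa(A,\pi)=c\lambda$.*

*Proof.* (a) By generic irreducibility, $K_{A,\sigma}(-z)K_{A,\sigma}(z)$ is scalar. Hence so is $\kappa^2$. Suppose σ is unitary. For generic imaginary $z$, the representations $A_{\pm z}\rtimes\sigma$ are irreducible, and they are unitary for the same inner product. So $K_{A,\sigma}(z)$ is a multiple of an isometry. In the limit, the same holds for $\kappa\neq0$.

(b), (c) Let $R_{A,B}$ be the leading coefficient of $M_{A,B}$. Since $A\times B$ is irreducible, $R_{B,A}R_{A,B}$ is a non-zero scalar, and so is $R_{A,A}$. By (1), the leading coefficient of $K_{A,B\rtimes\sigma}$ is a constant times $R_{B,A}(1\otimes\kappa)R_{A,B}$. For $B=A$, naturality gives (b). In both cases of (c), this operator acts on $A\rtimes\pi$ by a non-zero scalar $c\lambda$. That scalar is therefore the leading coefficient of $K_{A,\pi}$. ∎

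When $\kappa(A,\pi)$ is a scalar, this scalar depends only on the isomorphism class of π.

### 2.2. Diagrams

A *rectangle* is a set of boxes $[1,a]\times[1,b]$ with the product order, in which box $(i,j)$ has label $\rho'\nu^{j-i}$ for a fixed supercuspidal $\rho'$. Its labels lie on the *line* $\rho'\nu^{\mathbb Z}$. Its *first* and *last* labels are those of $(1,1)$ and $(a,b)$.

An order-convex subset $S$ of a rectangle defines an irreducible ladder representation $[S]$, whose Langlands segments are the columns of $S$. The full rectangle with first label $\rho\nu^{(a-b)/2}$ gives $u_\rho(a,b)$. We also allow $S=S^+\sqcup S^-$ with the two parts on different lines. Then $[S]=[S^+]\times[S^-]$, which is again irreducible. We call all these *diagram representations*. They include all twists of primes.

Let $J_k$ be the normalized Jacquet functor for the maximal parabolic whose Levi subgroup has first factor $GL_k$. By Kret and Lapid [KL],
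$$J_k[S]=\bigoplus_{S_1}\,[S_1]\otimes[S\setminus S_1],\tag{2}$$
where $S_1$ runs over the lower subsets of $S$ with $\deg[S_1]=k$. We call a summand of (2) a *cut*, its first factor a *prefix*, and its second factor a *suffix*.

Boxes with the same label form a chain. Hence a cut is determined by the cuspidal support of either factor. We note two consequences of (2).

**(D1)** For irreducible $A,B$, the spaces $\operatorname{Hom}([S],A\times B)$ and $\operatorname{Hom}(B\times A,[S])$ have dimension one if $A\otimes B$ is a cut of $[S]$. Otherwise they are zero. This is Frobenius reciprocity together with second adjointness.

**(D2)** Suppose a non-empty prefix of a rectangle $R$ is isomorphic to a suffix of a rectangle $R'$. Then both are rectangles, with the first label of $R$ and the last label of $R'$. Indeed, by (2), $[S]$ determines the labels of the minimal and maximal boxes of $S$.

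### 2.3. The operation ∂

For a subrepresentation $Y\subset B\rtimes N$, let $\partial_BY$ be the smallest subrepresentation $N'\subset N$ with $Y\subset B\rtimes N'$. If $B$ is irreducible, evaluation at $1$ maps $Y$ onto $B\otimes\partial_BY$. The operation $\partial_B$ preserves sums, commutes with morphisms in $N$, and sends non-zero subrepresentations to non-zero ones.

If $B_1\otimes B_2$ is a cut of $B$, then $B\rtimes N\subset B_1\rtimes(B_2\rtimes N)$. So $\partial_{B_1}Y\subset B_2\rtimes N$ is defined, and
$$\partial_{B_1}(B\rtimes N)=B_2\rtimes N.\tag{3}$$
Also, if $B$ is irreducible and $p:A\times B\to C$ is a non-zero morphism, then
$$\partial_C\bigl(p(A\rtimes Y)\bigr)=\partial_BY .\tag{4}$$

Both formulas hold because restriction of sections to a closed subset of a flag variety is surjective and induction is exact. For (3), restrict functions to the classical group of $B_2\rtimes N$ and apply the surjection $B\to B_1\otimes B_2$. For (4), restrict functions in $A\rtimes Y$ to the general linear group of $A\times B$ and apply the surjection $Y\to B\otimes\partial_BY$. The image is $(A\times B)\otimes\partial_BY$, which gives (4).

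## 3. A refinement of the geometric lemma

Let $A,B,C,D$ be diagram representations with $\deg A+\deg B=\deg C+\deg D$, and put $k=\deg C$. The geometric lemma [BZ] gives a filtration $J_k(A\times B)=\Phi_0\supset\Phi_1\supset\cdots$ with
$$\Phi_j/\Phi_{j+1}=\bigoplus\,(A_1\times B_1)\otimes(A_2\times B_2).\tag{5}$$
The sum runs over cuts $A_1\otimes A_2$ of $A$ and $B_1\otimes B_2$ of $B$ with $\deg A_2=j$ and $\deg A_1+\deg B_1=k$. If $\deg A=k$, then $\Phi_1$ is the Jacquet module of the space of functions vanishing at $1$.

Restricting functions to the smaller classical group and projecting to the Jacquet module gives a map
$$\operatorname{res}:(A\times B)\rtimes N\to J_k(A\times B)\rtimes N,$$
where induction on the right is in the second variable. If $\gamma:A\times B\to C\times D$ corresponds to $\phi:\Phi_0\to C\otimes D$ under Frobenius reciprocity, then $(\gamma f)(1)=\phi(\operatorname{res}f)$.

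**Lemma 2.** *Let $e=0$, or let $e=1$ and $\deg A=k$. Let $\phi:\Phi_e\to C\otimes D$ be a non-zero morphism. Then there are cuts $A_1\otimes A_2$ of $A$ and $B_1\otimes B_2$ of $B$, with $\deg A_2\ge e$, and surjections*
$$\phi_1:A_1\times B_1\to C,\qquad\phi_2:A_2\times B_2\to D,$$
*all depending only on φ, with the following property.*

*Let $W\subset B\rtimes N$ and $W'\subset D\rtimes N$ be subrepresentations. Suppose that $\phi(\operatorname{res}f)\in C\otimes W'$ for all $f\in A\rtimes W$; if $e=1$, assume this only for $f$ with $f(1)=0$ in $A\otimes W$. Then*
$$\phi_2(A_2\rtimes\partial_{B_1}W)\subset W'.$$

For $e=0$, the hypothesis holds whenever $\gamma(A\rtimes W)\subset C\rtimes W'$.

*Proof.* Let $j\ge e$ be maximal with $\phi(\Phi_j)\ne0$. Choose a summand of (5) on which φ is non-zero. By (D1), φ has the form $\phi_1\otimes\phi_2$ on this summand. By comparing cuspidal supports, φ vanishes on the other summands that involve the same cut of $A$.

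Let $X$ be the isotropic subspace of dimension $k$ whose stabilizer $Q$ defines $C\rtimes(-)$. Elements of $A\rtimes W$ are sections over the variety of isotropic subspaces $U$ of dimension $\deg A$. Consider the $Q$-orbits
$$O_l=\{U: U\perp X,\ \dim U/(U\cap X)=l\}.$$
Let $\mathcal W\subset A\rtimes W$ be the space of sections vanishing on the closed set $\bigcup_{l<j}O_l$. If $e=1$, then $O_0=\{X\}$, so $f(1)=0$ for all $f\in\mathcal W$.

The orbit $O_j$ is closed in the complement of $\bigcup_{l<j}O_l$. So the geometric lemma gives a surjection, natural in $W$,
$$\mathcal W\longrightarrow\bigoplus_{\deg A_2'=j}\operatorname{Ind}\bigl(A_1'\otimes A_2'\otimes J_i(W)\bigr),\qquad i=k-\deg A+j.\tag{6}$$
The sum is over cuts of $A$. The factor $A_1'$ is induced with the general linear variable of $J_i(W)$, and $A_2'$ with the classical variable.

Now view these sections as sections over flags $U\subset U'$ with $\dim U'=\deg A+\deg B$. The map res is restriction to the closed set where $X\subset U'$. On this set $U\perp X$, so $\operatorname{res}(\mathcal W)\subset\Phi_j\rtimes N$.

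The flags with $U\in O_j$ and $X\subset U'$ form a single $Q$-orbit, which fibres in two ways. Over $\{U':U'\supset X\}$, its fibre is the $j$-th orbit for $A\times B$. Over $O_j$, its fibre is the closed orbit for $J_i(B\rtimes N)$. Compute its term in the geometric lemma in these two orders. This shows that the map
$$\mathcal W\to(\Phi_j/\Phi_{j+1})\rtimes N$$
is the composite of (6) with the map induced by $\operatorname{res}:J_i(W)\to J_i(B)\rtimes N$.

The image of $J_i(W)$ in $B_1\otimes(B_2\rtimes N)$ is $B_1\otimes\partial_{B_1}W$. Hence φ maps the summand of (6) indexed by $A_1\otimes A_2$ onto $C\otimes\phi_2(A_2\rtimes\partial_{B_1}W)$. By hypothesis, this lies in $C\otimes W'$. ∎

The first application is the analogue of the argument of [KKKO]. For essentially Speh representations and split $Sp_{2n}$, $SO_{2n+1}$, compare [At, §3].

**Lemma 3.** *Let $A$ be a twist of a prime. Suppose that no non-empty prefix of $A^\theta$ is isomorphic to a suffix of $A$. Then, for irreducible π, the representation $A\rtimes\pi$ has a unique irreducible subrepresentation, and its isomorphism class determines that of π.*

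*The hypothesis holds if $A$ and $A^\theta$ have disjoint cuspidal supports. In that case $A\rtimes\pi$ also has a unique maximal proper subrepresentation.*

*Proof.* Let $N\ne 0$ have finite length and let $Y\subset A\rtimes N$. Let $K_0$ and γ be the leading coefficients of $K_{A^\theta,N}$ and $M_{A^\theta,A}$. The leading coefficient of $M_{A,A}$ is scalar, because $A\times A$ is irreducible. So (1) and naturality give
$$\gamma(A^\theta\rtimes Y)\subset A\rtimes K_0^{-1}(Y).$$
Apply Lemma 2 to γ. The prefix of $A^\theta$ that it produces is a suffix of $A$ by (D1), hence is empty. Its conclusion therefore reads
$$K_0(A^\theta\rtimes\partial_AY)\subset Y.$$
For $N=\pi$, this says that every non-zero $Y$ contains $\operatorname{im}K_0\ne0$. This proves uniqueness.

Suppose $\pi\not\cong\pi'$ give isomorphic subrepresentations. Take $N=\pi\oplus\pi'$, and let $Y$ be the graph of an isomorphism between them. Then $\partial_AY=N$, so $Y\supset\operatorname{im}K_0$. But $K_0$ is non-zero and block diagonal, while $Y$ meets both blocks trivially. This is a contradiction.

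The last assertion follows by taking contragredients. ∎

## 4. Self-dual primes

Fix a self-dual prime $T$ with data $(\rho,a,b)$, and put $m=\min(a,b)$. For $1\le r\le m$ put
$$D_r=u_\rho(a-m+r,\,b-m+r),$$
and let $D_0$ be the trivial representation of $GL_0$.

If $T$ is a Speh representation, an *index* $\mathbf r$ is an integer $r\in[0,m]$. Otherwise, an index is a pair $\mathbf r=(r_+,r_-)\in[0,m]^2$, and we put $D_r^\pm=D_r\nu^{\pm\alpha}$ and $D_{\mathbf r}=D^+_{r_+}\times D^-_{r_-}$.

Indices are ordered coordinatewise. Write $\mathbf m$ for the largest index, so that $T=D_{\mathbf m}$. Write $\mathbf m-1$ for the index with all coordinates $m-1$, and put $T^\flat=D_{\mathbf m-1}$. By (D2), the representations that are both a prefix and a suffix of $D_{\mathbf r}$ are exactly the $D_{\mathbf s}$ with $\mathbf s\le\mathbf r$.

For $\mathbf s\le\mathbf r$, let $L\otimes D_{\mathbf s}$ and $D_{\mathbf s}\otimes L'$ be the corresponding cuts of $D_{\mathbf r}$. By (D1), there are maps, unique up to scalars,
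$$\iota:D_{\mathbf r}\hookrightarrow L\times D_{\mathbf s},\qquad p:L'\times D_{\mathbf s}\twoheadrightarrow D_{\mathbf r},$$
$$\iota':D_{\mathbf r}\hookrightarrow D_{\mathbf s}\times L',\qquad p':D_{\mathbf s}\times L\twoheadrightarrow D_{\mathbf r}.$$

Let σ be irreducible, and put $N_{\mathbf r}=D_{\mathbf r}\rtimes\sigma$. For subrepresentations $Y\subset N_{\mathbf r}$ and $W\subset N_{\mathbf s}$, define
$$\partial^{\mathbf r}_{\mathbf s}Y=\partial_LY\subset N_{\mathbf s},\qquad I^{\mathbf r}_{\mathbf s}W=p(L'\rtimes W)\subset N_{\mathbf r}.$$
By (3) and (4), both operations send non-zero subrepresentations to non-zero ones, and the whole representation to the whole representation. Moreover,
$$\partial^{\mathbf t}_{\mathbf s}\,\partial^{\mathbf r}_{\mathbf t}=\partial^{\mathbf r}_{\mathbf s}\qquad(\mathbf s\le\mathbf t\le\mathbf r).\tag{7}$$
Indeed, cut $D_{\mathbf r}$ into three pieces along its suffixes $D_{\mathbf t}$ and $D_{\mathbf s}$. By (2), its embedding into the product of the three pieces is unique up to a scalar, so the order of the two cuts is immaterial.

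**Proposition 4.** *There is an index $\mathbf s\ne\mathbf m$, depending only on $T$, with the following property. Let σ be irreducible, $\kappa=\kappa(T,\sigma)$ and $\lambda\in\mathbb C$. Then every subrepresentation $Y\subset\ker(\kappa-\lambda)$ satisfies*
$$(\kappa+\lambda)\,I^{\mathbf m}_{\mathbf s}\partial^{\mathbf m}_{\mathbf s}Y\subset Y.$$

*Proof.* After multiplying by monomials in $z$, we may write
$$M_{T,T}(z)=1+zH+\cdots,\qquad K_{T,\sigma}(z)=\kappa+zK_1+\cdots.$$
On $T\rtimes N_{\mathbf m}$, the operators κ and $K_1$ act pointwise on the values of functions. By (1) and naturality, the first-order coefficient $H\kappa+\kappa H+K_1$ preserves $T\rtimes Y$.

Take $f\in T\rtimes Y$ with $f(1)=0$. Then $\kappa f=\lambda f$ and $(K_1f)(1)=0$. Evaluating at $1$ gives
$$(Hf)(1)\in T\otimes(\kappa+\lambda)^{-1}(Y),\tag{8}$$
where $(\kappa+\lambda)^{-1}(Y)$ denotes the preimage.

We next show that $f\mapsto(Hf)(1)$ comes from a non-zero morphism on $\Phi_1$. Let $k=\deg T$ and let $P\subset GL_{2k}$ be the parabolic of type $(k,k)$. Let $\pi_z$ denote the action on $T_z\times T$, and put $\ell_z(v)=(M_{T,T}(z)v)(1)$. For $g\in P$,
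$$\ell_z(\pi_z(g)v)=\delta_P^{1/2}(g)\,(T\otimes T_z)(g)\,\ell_z(v).\tag{9}$$
The subspace $\{v:v(1)=0\}$ is stable under $\pi_z(P)$ for all $z$. On it, $\ell_z=zh+O(z^2)$, where $h(v)=(Hv)(1)$. Divide (9) by $z$ and let $z\to0$. We find that $h$ is $P$-equivariant, so it induces a morphism $\phi:\Phi_1\to T\otimes T$.

Suppose $h=0$. Then there is a linear map $t$ with $\ell_z(v)\equiv(1+zt)\,v(1)$ modulo $z^2$ for all $v$. Apply (9) to $g=(\varpi 1_k,1_k)$, where ϖ is a uniformizer of $E$. This gives $|\varpi|_E^{kz}\equiv1$ modulo $z^2$, which is false. So $\phi\ne0$.

For $f$ as in (8), we have $(Hf)(1)=\phi(\operatorname{res}f)$. Apply Lemma 2 with
$$A=B=C=D=T,\qquad e=1,\qquad W=Y,\qquad W'=(\kappa+\lambda)^{-1}(Y).$$
By (D1), the proper prefix $A_1$ is also a suffix of $T$. Hence $A_1=D_{\mathbf s}$ for some $\mathbf s\neq\mathbf m$. It follows that $A_2=L'$, $B_1=L$ and $B_2=D_{\mathbf s}$, and that $\phi_2$ is a multiple of $p$. The conclusion of Lemma 2 is now the assertion. ∎

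Write $\mathbf s\ll\mathbf r$ if, in each coordinate, either $s<r$ or $s=r=0$.

**Proposition 5.** *Let σ be irreducible and let $\mathbf s\ll\mathbf r$. If $Y\subset N_{\mathbf r}$ is a non-zero subrepresentation with $I^{\mathbf r}_{\mathbf s}\partial^{\mathbf r}_{\mathbf s}Y\subset Y$, then $Y=N_{\mathbf r}$.*

*Proof.* Put $W=\partial^{\mathbf r}_{\mathbf s}Y\neq0$. It suffices to show that $W=N_{\mathbf s}$. We use induction on the sum of the coordinates of $\mathbf s$. If $\mathbf s=0$, then $N_{\mathbf s}=\sigma$ is irreducible and we are done.

Otherwise, consider the non-zero map
$$\gamma=\iota p:L'\times D_{\mathbf s}\to L\times D_{\mathbf s}.$$
By hypothesis, $\gamma(L'\rtimes W)\subset\iota(Y)\subset L\rtimes W$. Apply Lemma 2 to γ. The suffix $B_2$ of $D_{\mathbf s}$ is also a prefix by (D1), so $B_2=D_{\mathbf t}$ for some $\mathbf t\le\mathbf s$. The conclusion of the lemma is
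$$I^{\mathbf s}_{\mathbf t}\partial^{\mathbf s}_{\mathbf t}W\subset W.$$

We claim that $\mathbf t\ll\mathbf s$. Suppose instead that $t=s>0$ in some coordinate. Then $A_2$ and $B_1$ have no boxes on the corresponding line. Now $A_1\otimes A_2$ is a cut of $L'$, and $B_1\otimes A_1$ is a cut of $L$. So the parts of $L$ and $L'$ on this line are isomorphic. But since $0<s<r$, the first has one minimal box and the second has two. This proves the claim.

By induction, $W=N_{\mathbf s}$. ∎

**Proof of Theorem B.** Let $\mathbf s$ be as in Proposition 4. Here there is only one coordinate, so $\mathbf s\le\mathbf m-1$.

(1) If $T\rtimes\sigma$ is irreducible, then κ is scalar by Schur's lemma. Conversely, suppose $\kappa=\lambda$, so that $\lambda\ne0$. Proposition 4 gives $I^{\mathbf m}_{\mathbf s}\partial^{\mathbf m}_{\mathbf s}Y\subset Y$ for every subrepresentation $Y$, and Proposition 5 gives irreducibility. By Lemma 1(c), $\kappa(T,T\rtimes\sigma)$ is again scalar, so we can iterate.

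(2) Now $N_{\mathbf m-1}$ is irreducible. By (7), $I^{\mathbf m}_{\mathbf s}\partial^{\mathbf m}_{\mathbf s}Y=N_{\mathbf m}$ for every non-zero $Y$. So Proposition 4 becomes
$$0\ne Y\subset\ker(\kappa-\lambda)\quad\Longrightarrow\quad(\kappa+\lambda)N_{\mathbf m}\subset Y.\tag{10}$$

Suppose $\kappa^2=\lambda^2\ne0$. Then $N_{\mathbf m}$ is the direct sum of the eigenspaces $(\kappa\pm\lambda)N_{\mathbf m}$. By (10), each is zero or irreducible. By Lemma 1(c), they are inequivalent.

Suppose $\kappa^2=0$. By Lemma 1(b), κ kills every irreducible subrepresentation. By (10), every such subrepresentation equals $\kappa N_{\mathbf m}$. ∎

## 5. Proof of Theorem A

**Proposition 6.** *Let $T$ be a self-dual prime and let σ be irreducible and unitary. If $T^\flat\rtimes\sigma$ is irreducible, then $T\rtimes\sigma$ is the direct sum of the eigenspaces of $\kappa=\kappa(T,\sigma)$. There are at most two, and each is irreducible.*

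*Proof.* By Lemma 1(a), only irreducibility needs proof. Let $\mathbf s$ be as in Proposition 4. If $\mathbf s\le\mathbf m-1$, then (10) holds as before and we are done.

Otherwise $T=D_m^+\times D_m^-$. After exchanging the two lines if necessary, $\mathbf s=(s,m)$ with $s<m$. Put
$$\mathbf t=(m-1,m),\qquad X=D_m^-\rtimes\sigma.$$
Then $N_{(r,m)}=D_r^+\rtimes X$. For a subrepresentation $S\subset X$, the operations ∂ and $I$ between such indices send $D_r^+\rtimes S$ to $D_{r'}^+\rtimes S$.

Since $2\alpha\notin\mathbb Z$, Lemma 3 applies to $D_m^\pm$. The representation $D^+_{m-1}\rtimes\sigma$ is irreducible, because $T^\flat\rtimes\sigma$ is. Hence
$$N_{\mathbf t}\cong D_m^-\rtimes(D^+_{m-1}\rtimes\sigma)$$
has a unique irreducible subrepresentation $w$ and a unique maximal proper subrepresentation.

Let $S\subset X$ be irreducible, and put $Y_0=D_m^+\rtimes S$. It is semisimple, because it lies in the unitary representation $N_{\mathbf m}$. By Lemma 3 it is therefore irreducible. By Lemma 1(b), κ acts on it by a scalar $\lambda\neq0$.

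Since $w\subset D^+_{m-1}\rtimes S$, the non-zero representation $I^{\mathbf m}_{\mathbf s}\partial^{\mathbf t}_{\mathbf s}w$ lies in $Y_0$, and so equals $Y_0$. Let $Y\subset\ker(\kappa-\lambda)$ be irreducible. Then $w\subset\partial^{\mathbf m}_{\mathbf t}Y$, so (7) and Proposition 4 give $Y\supset(\kappa+\lambda)Y_0=Y_0$. By semisimplicity, $\ker(\kappa-\lambda)=Y_0$.

If $S=X$, we are done. Otherwise,
$$\partial^{\mathbf m}_{\mathbf t}Y_0=D_{m-1}^+\rtimes S\ne N_{\mathbf t}.$$
The operation $\partial^{\mathbf m}_{\mathbf t}$ preserves sums, and $N_{\mathbf t}$ has a unique maximal proper subrepresentation. So some irreducible $Y\subset\ker(\kappa+\lambda)$ satisfies $\partial^{\mathbf m}_{\mathbf t}Y=N_{\mathbf t}$. Then (7) and Proposition 4 give
$$Y\supset(\kappa-\lambda)N_{\mathbf m}=\ker(\kappa+\lambda).$$
So the second eigenspace is irreducible too. ∎

If a prime $T$ is not self-dual, then $T$ and $T^\theta$ have disjoint cuspidal supports. Lemma 3 and semisimplicity give:
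$$T\rtimes\pi\text{ is irreducible if }T\text{ is a non-self-dual prime and }\pi\text{ is irreducible unitary.}\tag{11}$$

### Step 1: multiplicity one

Choose a list of primes $P_1,\dots,P_l$ that contains the prime factors of τ with their multiplicities. Choose it so that each self-dual $P_j$ with $m(P_j)>1$ is preceded somewhere in the list by $P_j^\flat$. Put
$$\Sigma_i=P_i\times\dots\times P_1\rtimes\sigma.$$
We show by induction on $i$ that $\Sigma_i$ has a decomposition into irreducible summands π such that:

- $\kappa(P_j,\pi)$ is a scalar for each self-dual $P_j$ with $j\le i$;
- different summands give different families of these scalars.

This is trivial for $i=0$. Assume it for $i$, and let π be one of the summands. By Proposition 6 and induction on $j$, the representation $P_j\rtimes\pi$ is irreducible for each self-dual $P_j$ with $j\le i$.

If $P_{i+1}$ is not self-dual, then $P_{i+1}\rtimes\pi$ is irreducible by (11). If it is self-dual, then $P_{i+1}^\flat\rtimes\pi$ is irreducible by the choice of the list. By Proposition 6, $P_{i+1}\rtimes\pi$ is then a sum of at most two irreducible eigenspaces.

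By Lemma 1(c), passing from π to a summand of $P_{i+1}\rtimes\pi$ multiplies each old scalar by a non-zero constant independent of π. When $P_{i+1}$ is self-dual, the same lemma shows that $\kappa(P_{i+1},\cdot)$ is a scalar for each new summand, and that this scalar distinguishes the two eigenspaces. This completes the induction.

The scalars are isomorphism invariants, so $\Sigma_l$ is multiplicity free. Finally, $\Sigma_l\cong\tau''\rtimes(\tau\rtimes\sigma)$ for some $\tau''$. A repeated summand of $\tau\rtimes\sigma$ would therefore give a repeated summand of $\Sigma_l$. This proves (1).

### Step 2: one self-dual prime

*Claim.* For a self-dual prime $T$ and irreducible unitary σ, the length of $T\rtimes\sigma$ is at most $m(T)+1$. The length is one if $\kappa(T,\sigma)$ is scalar.

We use induction on $m=m(T)$. The case $m=1$ is Proposition 6. Let $m>1$ and put $Z=T^\flat$. Write the decompositions into irreducibles as
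$$T\rtimes\sigma=Y_1\oplus\dots\oplus Y_x,\qquad Z\rtimes\sigma=W_1\oplus\dots\oplus W_y.$$
By induction, $y\le m$.

By Lemma 1, each $\kappa(Z,W_j)$ is scalar. So $Z\rtimes W_j$ is irreducible, by induction. Proposition 6 now shows that $T\rtimes W_j$ has length at most two. If $\kappa(T,\sigma)$ is scalar, then so is $\kappa(T,W_j)$ by Lemma 1(c), and $T\rtimes W_j$ is irreducible.

Use the maps of §4 for the pair of indices $\mathbf m-1\le\mathbf m$, and abbreviate the two operations to ∂ and $I$. Define
$$c:Z\times T\xrightarrow{\ \iota\ }Z\times L\times Z\xrightarrow{\ p'\ }T\times Z,$$
$$c':T\times Z\xrightarrow{\ \iota'\ }Z\times L'\times Z\xrightarrow{\ p\ }Z\times T.$$
For $Y\subset T\rtimes\sigma$ and $W\subset Z\rtimes\sigma$, formulas (4) and (3) give
$$\partial_T\bigl(c(Z\rtimes Y)\bigr)=\partial Y,\qquad\partial_Z\bigl(c'(T\rtimes W)\bigr)=IW.\tag{12}$$
In particular, $c$ and $c'$ are non-zero. Since $T\times Z$ is irreducible, they are isomorphisms, inverse to each other up to a scalar.

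By Step 1, $T\times Z\rtimes\sigma$ is multiplicity free. So each of its irreducible summands lies in exactly one $c(Z\rtimes Y_i)$ and in exactly one $T\rtimes W_j$. Form a bipartite multigraph with vertices $Y_i$ and $W_j$, and with one edge for each such summand. No vertex is isolated.

This graph is connected. To see this, take a connected component. Let $Y$ be the sum of its vertices $Y_i$, and $W$ the sum of its vertices $W_j$. Then $c(Z\rtimes Y)=T\rtimes W$, so (12) gives $\partial Y=W$ and $IW=Y$. By Proposition 5, $Y=T\rtimes\sigma$. Hence the component is the whole graph.

A connected graph on $x+y$ vertices has at least $x+y-1$ edges. Each $W_j$ lies on at most two edges, so $x+y-1\le2y$. Therefore
$$x\le y+1\le m+1.$$
If $\kappa(T,\sigma)$ is scalar, each $W_j$ lies on exactly one edge. Then $x+y-1\le y$, so $x=1$. This proves the claim.

### Step 3: conclusion

For irreducible unitary π, let $\mathcal S(\pi)$ be the set of primes $T$ for which $T\rtimes\pi$ is irreducible. By (11) and Step 2, it consists of all non-self-dual primes together with the self-dual primes $T$ for which $\kappa(T,\pi)$ is scalar.

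Let $T'$ be a prime and let $\pi'$ be an irreducible summand of $T'\rtimes\pi$. By Lemma 1,
$$\mathcal S(\pi')\supset\mathcal S(\pi)\cup\{T'\}.$$

Now induce with the prime factors of τ one at a time, starting with $T_1,\dots,T_n$. The factor $T_i$ multiplies the length by at most $m(T_i)+1$. Every later factor leaves the length unchanged. At the end, $\mathcal S(\pi)$ contains all prime factors of τ for every summand π, and this persists under further induction. This proves (2) and (3).

If all $T_i$ lie in $\mathcal S(\sigma)$, then every step is irreducible. If some $T_i\rtimes\sigma$ is reducible, then so is $\tau\rtimes\sigma$. This proves (4). ∎

## 6. Proof of Corollary C

(1) We follow Atobe's reduction to $s=0$ [At, §3].

By (D2), $A=u_\rho(a,b)\nu^s$ satisfies the hypothesis of Lemma 3 unless it has an $i\times j$ suffix whose first and last labels have opposite exponents. This condition means $2s=(a-i)-(b-j)$. So the socle of $A\rtimes\sigma$ is irreducible unless $2s$ is an integer in $[1-b,a-1]$.

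The case $s=0$ is Theorem A. In the remaining cases, (2) gives an embedding $A\hookrightarrow A'\times T'$, where
$$(A',T')=\begin{cases}\bigl(u_\rho(2s,b)\nu^{a/2},\ u_\rho(a-2s,b)\bigr)&\text{if }s>0,\\[2pt] \bigl(u_\rho(a,-2s)\nu^{-b/2},\ u_\rho(a,b+2s)\bigr)&\text{if }s<0.\end{cases}$$
By the criterion just obtained, $A'$ satisfies the hypothesis of Lemma 3.

Thus $A\rtimes\sigma$ embeds in $\bigoplus_\pi A'\rtimes\pi$, where π runs over the irreducible summands of $T'\rtimes\sigma$. By Theorem A, these summands are pairwise inequivalent and number at most $\min(a,b)+1$. By Lemma 3, the socles of the $A'\rtimes\pi$ are irreducible and pairwise inequivalent. The assertion follows.

(2) If $T\rtimes\sigma$ is irreducible, this is the usual construction of complementary series.

Suppose it is reducible. By Theorem A(4) and Lemma 1(a), $\kappa(T,\sigma)$ has eigenvectors $v_\pm$ with opposite non-zero eigenvalues. We finish with the standard argument of [MT, §2]. For small $s>0$, the representation $T\nu^s\rtimes\sigma$ is irreducible. So every invariant hermitian form on it is a multiple of
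$$(v,v')\mapsto\langle K_{T,\sigma}(s)v,v'\rangle,$$
where $\langle\ ,\ \rangle$ is the inner product of the compact model. As $s\to0$, the ratio of the values of this form at $(v_+,v_+)$ and $(v_-,v_-)$ tends to a negative number. Hence, for small $s>0$, no multiple of the form is positive definite. ∎

## References

- [At] H. Atobe, *On the socles of certain parabolically induced representations of p-adic classical groups*, Represent. Theory 26 (2022); arXiv:2109.12819.
- [AM] H. Atobe, A. Mínguez, *Unitary dual of p-adic split $SO_{2n+1}$ and $Sp_{2n}$: the good parity case (and slightly beyond)*, arXiv:2505.09991.
- [Be] J. Bernstein, *P-invariant distributions on GL(N) and the classification of unitary representations of GL(N) (non-archimedean case)*, Lecture Notes in Math. 1041 (1984), 50–102.
- [BZ] J. Bernstein, A. Zelevinsky, *Induced representations of reductive p-adic groups I*, Ann. Sci. ÉNS 10 (1977), 441–472.
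- [BS] B. Bošnjak, A. Stadler, *Irreducibility of the parabolic induction of essentially Speh representations and a representation of Arthur type over a p-adic field*, arXiv:2504.01226.
- [Go] D. Goldberg, *Reducibility of induced representations for Sp(2n) and SO(n)*, Amer. J. Math. 116 (1994), 1101–1151.
- [HJLLZ] A. Hazeltine, D. Jiang, B. Liu, C.-H. Lo, Q. Zhang, *On the complementary Arthur representations and unitary dual for p-adic classical groups*, arXiv:2505.11381.
- [HLL] A. Hazeltine, B. Liu, C.-H. Lo, *The intersection of local Arthur packets for even orthogonal groups and applications*, arXiv:2609.27261.
- [KKKO] S.-J. Kang, M. Kashiwara, M. Kim, S.-j. Oh, *Simplicity of heads and socles of tensor products*, Compos. Math. 151 (2015), 377–396.
- [KL] A. Kret, E. Lapid, *Jacquet modules of ladder representations*, C. R. Math. Acad. Sci. Paris 350 (2012), 937–940.
- [LM] E. Lapid, A. Mínguez, *Geometric conditions for □-irreducibility of certain representations of the general linear group over a non-archimedean local field*, Adv. Math. 339 (2018), 113–190.
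- [Lo] C.-H. Lo, *On unitary representations of p-adic $Sp_{2n}$ and $SO_{2n+1}$ of purely bad parity*, arXiv:2610.41742.
- [Mœ] C. Mœglin, *Paquets d'Arthur pour les groupes classiques; point de vue combinatoire*, arXiv preprint, October 2006.
- [MT] G. Muić, M. Tadić, *Unramified unitary duals for split classical p-adic groups; the topology and isolated representations*, Clay Math. Proc. 13 (2011).
- [OV] A. Okounkov, A. Vershik, *A new approach to representation theory of symmetric groups*, Selecta Math. 2 (1996), 581–605.
- [Sa] F. Sauvageot, *Principe de densité pour les groupes réductifs*, Compositio Math. 108 (1997), 151–184.
- [Ta] M. Tadić, *Classification of unitary representations in irreducible representations of general linear group (non-archimedean case)*, Ann. Sci. ÉNS 19 (1986), 335–382.
- [Wa] J.-L. Waldspurger, *La formule de Plancherel pour les groupes p-adiques, d'après Harish-Chandra*, J. Inst. Math. Jussieu 2 (2003), 235–333.
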